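\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\dm}{d_{\mathrm m}}
\newcommand{\ds}{d_{\mathrm s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Martingale dimensions at non-polar points\\ and on generalized Sierpinski carpets}
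\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two theorems on diffusions of martingale dimension one. First, the pointwise index of an arbitrary strongly local regular Dirichlet form is at most one at almost every point of positive capacity. This removes the partitions, the balance conditions and all uniformity from a recent criterion of Hino. Second, Brownian motion on every generalized Sierpinski carpet, in every ambient dimension, has martingale dimension one. This was previously known when the spectral dimension is less than two, and it answers a question of Eriksson-Bique and Murugan. In the remaining cases all points are polar, and the proof rests instead on reflection symmetry and the boundary Harnack principle.
\end{abstract}

\section{Introduction}
The AF-martingale dimension $\dm$ of a symmetric diffusion is the number of martingale additive functionals needed to represent all the others by stochastic integrals. It equals $D$ for Brownian motion on $\R^D$. On a fractal there are no coordinates from which to read it off, and its value can be far below the other dimensions of the space.

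Kusuoka \cite{Ku89} showed that $\dm=1$ on Sierpinski gaskets. Hino extended this to nested fractals \cite{Hi08} and to post-critically finite self-similar sets \cite{Hi13}. In \cite{Hi13} he also proved that on generalized Sierpinski carpets $\dm$ is at most the spectral dimension $\ds$. In \cite[Theorem~3.3]{Hi25} he gave a criterion for $\dm=1$ that does not involve self-similarity. It requires a sequence of partitions on which the energies of harmonic functions and the relative capacities, including those of single points, are balanced uniformly in the scale.

General upper bounds have advanced as well. Murugan \cite{Mu24} identified $\dm$ with Cheeger's analytic dimension under Gaussian heat kernel estimates. Eriksson-Bique and Murugan \cite{EM25} proved the energy image density conjecture and deduced that $\dm<\infty$ under sub-Gaussian estimates. Chen and Murugan \cite{CM26} then obtained $\dm\le\ds$ under volume doubling, a Poincar\'e inequality and a capacity upper bound. These results do not determine $\dm$ on a carpet with $\ds\ge2$, such as the Menger sponge or the three-dimensional standard carpet. Whether some generalized Sierpinski carpet has $\dm>1$ is posed as an open question in \cite[Section~2.4]{EM26}.

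This paper improves the criterion of \cite{Hi25} and settles that question. Theorem~\ref{th:polar} says that $\dm=1$ as soon as the form is non-zero and almost every point, with respect to the energy measures, has positive capacity. Nothing else is assumed. Theorem~\ref{th:carpet} says that $\dm=1$ on \emph{every} generalized Sierpinski carpet. This includes carpets of arbitrarily large spectral dimension, on which every point has zero capacity.

Theorem~\ref{th:polar} is a short combination of two existing ideas: the energy image density property of \cite{EM25} and the logarithmic cutoff used in \cite{Hi13,Hi25}. Most of the paper is devoted to Theorem~\ref{th:carpet}. If $\dm\ge2$ on a carpet in $\R^D$, a blow-up in the manner of \cite{Hi13} yields two harmonic functions whose gradients are orthogonal and of equal length. We blow this pair up again, now at a vertex surrounded by $2^D$ cells. By the boundary Harnack principle, its odd part in the $i$th variable becomes a multiple of the positive harmonic function $U_i$ of the $i$th half-space, and the vertex can be chosen so that one of these multiples is non-zero.

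The difficulty is the even part, which could dominate all the odd parts. Reflections in the diagonal hyperplanes show that its limit is invariant under the whole symmetry group of the cube. Since this limit is orthogonal to one $U_i$, it is orthogonal to all of them, and this forces it to be constant. It then follows that $U_1,\dots,U_D$ have orthogonal gradients of equal length. Thus $\dm\ge2$ implies $\dm\ge D$, which contradicts $\dm\le\ds<D$.

Section~\ref{sec:def} recalls the analytic description of $\dm$. Section~\ref{sec:results} states the two theorems and prepares the tools on carpets. The proofs are in Section~\ref{sec:proof}, and Section~\ref{sec:ex} contains examples, including the derivation of \cite[Theorem~3.3]{Hi25} from Theorem~\ref{th:polar}.

\subsection*{Notation}
\begin{itemize}
\item On $\R^D$ we use the maximum norm $|x|$. The set $B(x,r)$ is the open ball for this norm in the subset of $\R^D$ under discussion.
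\item $W$ is the group of signed permutations of the coordinates of $\R^D$, and $R_i\in W$ changes the sign of $x_i$.
\item $\cL^2$ is the Lebesgue measure on $\R^2$, and $f_*\eta$ is the image of a measure $\eta$ under $f$.
\item $c$ and $C$ are positive constants whose values may change.
\end{itemize}

\section{Martingale dimensions and energy measures}\label{sec:def}
Let $K$ be a locally compact separable metrizable space, $\mu$ a Radon measure with full support, and $(\cE,\cF)$ a strongly local regular Dirichlet form on $L^2(K,\mu)$. We refer to \cite{FOT11} for the general theory. Elements of $\cF$ are taken quasi-continuous, and $\Cp_1$ is the $1$-capacity. For an open set $O$ we put
\[
\cC(O)=\cF\cap C_c(O),\qquad \cF_O=\{f\in\cF\mid f=0\text{ q.e.\ outside }O\}.
\]
The space $\cC(O)$ is dense in $\cF_O$.

The mutual energy measure $\nu_{f,g}$ is normalized by $\nu_{f,g}(K)=2\cE(f,g)$, and $\nu_f=\nu_{f,f}$. Energy measures obey the chain rule and the Cauchy--Schwarz inequality, and they do not charge sets of zero capacity. Moreover, $\nu_f$ does not charge the level sets of $f$. Energy measures are also defined for functions that are locally in $\cF$.

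Fix a minimal energy-dominant measure $\nu$. This means that $\nu(A)=0$ exactly when $\nu_f(A)=0$ for all $f\in\cF$. Given a dense sequence $\{f_i\}$ in $\cF$, the \emph{pointwise index} is
\[
p(x)=\sup_N\ \rank\Bigl(\frac{\dd\nu_{f_i,f_j}}{\dd\nu}(x)\Bigr)_{i,j=1}^N.
\]

\begin{theorem}[{\cite[Propositions~2.10, 2.11 and Theorem~3.4]{Hi10}}]\label{th:index}
Up to $\nu$-null sets, $p$ does not depend on the dense sequence. The AF-martingale dimension $\dm$ is the $\nu$-essential supremum of $p$, and $\dm\ge1$ if $\cE\not\equiv0$.
\end{theorem}

The matrices above are non-negative definite. Hence, up to a null set, $\{p\ge2\}$ is the union over pairs $f_i,f_j$ of the sets on which the $2\times2$ matrix of the pair is invertible.

We call $u$ \emph{harmonic} on $O$ if it is continuous and locally in $\cF$ on $O$, and $\cE(u,\ph)=0$ for all $\ph\in\cC(O)$. Testing with $\ph^2u$ gives the Caccioppoli inequality
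\begin{equation}\label{eq:cacc}
\int\ph^2\,\dd\nu_u\le4\int|u|^2\,\dd\nu_\ph,\qquad\ph\in\cC(O).
\end{equation}
For complex functions we extend $\cE$ and $\nu_{f,g}$ \emph{bilinearly}, and we write $\nu_h$ for the positive measure $\nu_{h,\bar h}$. Test functions are real unless stated otherwise.

\begin{definition}
A complex harmonic function $h=h_1+\sqrt{-1}\,h_2$ is \emph{conformal} if $\nu_{h,h}=0$. Equivalently, $\nu_{h_1}=\nu_{h_2}$ and $\nu_{h_1,h_2}=0$.
\end{definition}

On a Riemannian manifold, these are the harmonic morphisms into the plane.

\section{Main results and preliminary arguments}\label{sec:results}
\subsection{Statement of the results}
Let $P=\{x\in K\mid\Cp_1(\{x\})=0\}$ be the set of polar points. It is a Borel set, because $x\mapsto\Cp_1(\{x\})$ is upper semicontinuous.

\begin{theorem}\label{th:polar}
For every strongly local regular Dirichlet form, $p\le1$ holds $\nu$-a.e.\ on $K\setminus P$. In particular, if $\cE\not\equiv0$ and $\nu(P)=0$, then $\dm=1$.
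\end{theorem}

Next, fix integers $D\ge2$ and $l\ge3$, and a non-empty \emph{proper} subset $S$ of $\{0,\dots,l-1\}^D$. Put $\psi_s(x)=(x+s)/l$ and $K_1=\bigcup_{s\in S}\psi_s([0,1]^D)$. A family of cubes is called \emph{face-connected} if any two members are joined by a chain in the family in which consecutive cubes share a $(D-1)$-dimensional face.

\begin{definition}
The non-empty compact set $K$ with $K=\bigcup_{s\in S}\psi_s(K)$ is a \emph{generalized Sierpinski carpet} if the following hold.
\begin{itemize}
\item[(G1)] $K_1$ is invariant under the isometries of $[0,1]^D$.
\item[(G2)] $K_1$ is connected.
\item[(G3)] For each point $z$, the cubes $\psi_s([0,1]^D)$, $s\in S$, that contain $z$ are face-connected.
\item[(G4)] $[0,1]\times\{0\}^{D-1}\subset K_1$.
\end{itemize}
\end{definition}

This is the definition of \cite{BB99} as amended in \cite{BBKT10}; see \cite{Ka10} for the equivalent forms of the non-diagonality condition (G3). Let $\mu$ be the uniform self-similar probability measure on $K$. Let $(\cE,\cF)$ be the canonical Dirichlet form, that is, the form of Brownian motion on $K$ \cite{BB99,KZ92,BBKT10}.

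\begin{theorem}\label{th:carpet}
On every generalized Sierpinski carpet, the canonical Dirichlet form has AF-martingale dimension one.
\end{theorem}

For a word $w$ of length $m$ over $S$, we write $\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_m}$ and call $\psi_w(K)$ an \emph{$m$-cell}. Its vertices, edges, faces and center are those of the cube $\psi_w([0,1]^D)$. The canonical form is non-zero, strongly local and regular. We use the following further known properties.
\begin{itemize}
\item[(F1)] The form is invariant under the isometries of $[0,1]^D$. A function $f\in C(K)$ belongs to $\cF$ if and only if $f\circ\psi_s\in\cF$ for all $s\in S$. In that case $\cE(f,f)=\rho\sum_{s\in S}\cE(f\circ\psi_s,f\circ\psi_s)$, with a constant $\rho>0$. See \cite[Section~4.3 and Proposition~5.1]{Hi13} or \cite[Section~2]{Ka23}.
\item[(F2)] The functions of zero energy are exactly the constants. The elliptic Harnack inequality holds: for some $C>1$ and $\delta\in(0,1)$, every non-negative weakly harmonic function on a ball $B(x,r)$ satisfies $\operatorname{ess\,sup}u\le C\operatorname{ess\,inf}u$ on $B(x,\delta r)$. See \cite{BB99} and \cite[Section~4]{BBKT10}.
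\item[(F3)] Neither $\mu$ nor $\nu$ charges the boundary of any cube $\psi_w([0,1]^D)$. For $\nu$, see \cite[Proposition~4.15]{Hi13}.
\item[(F4)] $\dm<D$. Indeed, $\dm\le\ds=2d_{\mathrm f}/d_{\mathrm w}$ by \cite[Theorem~4.16]{Hi13}, where $d_{\mathrm f}=\log\#S/\log l<D$, and the walk dimension satisfies $d_{\mathrm w}\ge2$ by \cite[Corollary~5.3]{BB99}.
\end{itemize}
By (F2), bounded weakly harmonic functions have locally H\"older continuous versions, with uniform estimates. By (F1) and (F3), if $f,g\in\cF\cap C(K)$ and $A$ is a Borel subset of the $m$-cell $\psi_w(K)$, then
\begin{equation}\label{eq:cell}
\nu_{f,g}(A)=\rho^m\,\nu_{f\circ\psi_w,\,g\circ\psi_w}(\psi_w^{-1}(A)).
\end{equation}
In particular, a continuous function whose energy measure vanishes on a cell is constant on that cell.

\subsection{The tangent cone at a full vertex}
For the rest of this section, $K$ is a generalized Sierpinski carpet. By (G1) and (G4), a cell contains all its edges. By (G1), a point of $K$ that lies in the cube of a cell belongs to that cell. We also have the following two facts.
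\begin{itemize}
\item[(C1)] The $(m+1)$-cells in a given $m$-cell are face-connected.
\item[(C2)] The $m$-cells containing a given point $z$ are face-connected.
\end{itemize}
The first follows from (G2) and (G3). The second follows by induction on $m$. Indeed, (G3) applies inside each parent cell containing $z$. If two such parents share a face, then the reflection in that face carries a child containing $z$ to a face-adjacent child of the other parent.

A point $v\in l^{-m}\Z^D$ is a \emph{full vertex} of level $m$ if it is a vertex of $2^D$ distinct $m$-cells. It is then a full vertex of every higher level.

\begin{lemma}\label{lem:full}
A face shared by two cells of the same level contains a full vertex.
\end{lemma}
\begin{proof}
We may assume that the face is orthogonal to the first axis. Suppose that $v$ is a common vertex of $2^k$ cells of level $m$ which are permuted transitively by the reflections in the hyperplanes $\{x_i=v_i\}$, $i\le k$. For $k=1$, any vertex of the given face has this property.

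If $k<D$, these cells have a common edge issuing from $v$ parallel to the $(k+1)$st axis. Let $v'$ be the point of this edge at distance $l^{-m-1}$ from $v$. By (G4), each of the cells contains two $(m+1)$-cells with vertex $v'$. So $v'$ has the same property with $k+1$ in place of $k$, and it lies in the given face. Induction on $k$ completes the proof.
\end{proof}

In particular, full vertices exist. Their common local model is the cone
\[
X=\bigcup_{n\ge0}\ \bigcup_{\sg\in W}l^n\sg(K).
\]
It is a union of $m$-cells for every $m\in\Z$, and its $0$-cells are translates of $K$. We equip $X$ with the sum of the translates of $\mu$. Consider the functions in $C_c(X)$ whose restriction to each $0$-cell is a translate of an element of $\cF$, and define their energy by summing over the $0$-cells. The closure of this form is a strongly local regular Dirichlet form, for which we keep the notation $(\cE,\cF)$.

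Let $T(x)=l^j\sg x+b$ with $\sg\in W$, and let $O\subset\R^D$ be open. We call $T$ a \emph{local similarity} on $O$ if, for some $m$, it carries the $m$-cells meeting $O$ bijectively onto the $(m-j)$-cells meeting $T(O)$. The cells on either side may be those of $K$ or of $X$. By (F1) and \eqref{eq:cell}, the map $f\mapsto f\circ T$ then identifies the test functions on the two sides, and $T_*\nu_{f\circ T,g\circ T}=\rho^j\nu_{f,g}$. It therefore preserves harmonicity and conformality.

The elements of $W$ and the map $x\mapsto lx$ are local similarities of all of $X$. If $v$ is a full vertex of level $m$, then $x\mapsto v+l^{-m}x$ is a local similarity from $B(0,1)\subset X$ onto a neighborhood of $v$ in $K$. So every bounded part of $X$ is a copy of a part of $K$. Consequently, (C1), (C2), (F3) and Lemma~\ref{lem:full} hold on $X$, and so does the Harnack inequality at all scales.

\begin{lemma}\label{lem:compact}
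On an open subset of $K$ or $X$, a locally uniformly bounded sequence of harmonic functions has a locally uniformly convergent subsequence. If harmonic functions $u_n$ and $v_n$ converge locally uniformly to $u$ and $v$, then $u$ and $v$ are harmonic, and $\nu_{u_n,v_n}\to\nu_{u,v}$ in total variation on compact sets.
\end{lemma}
\begin{proof}
The first claim follows from the H\"older estimates. Applying \eqref{eq:cacc} to $u_n-u_k$ shows that $\{\ph u_n\}$ is a Cauchy sequence in $\cF$ for every test function $\ph$. The same holds for $v_n$, and the second claim follows.
\end{proof}

\subsection{Odd harmonic functions on the cone}
In this subsection, $t(x)$ is either $x_i$ or $x_i-x_j$ with $i\ne j$. Let $R\in W$ be the reflection in the hyperplane $\{t=0\}$, and put
\[
H=X\cap\{t=0\},\qquad\Om=X\cap\{t>0\}.
\]
A function is \emph{odd} if $f\circ R=-f$, and \emph{even} if $f\circ R=f$. Every cell or its mirror image has a vertex in $\Om$, so $\partial\Om=H$.

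\begin{lemma}\label{lem:uniform}
The set $\Om$ is a uniform domain. More precisely, any $x,y\in\Om$ are joined by a curve of length at most $C|x-y|$ on which $t(z)\ge c\min\{|z-x|,|z-y|\}$.
\end{lemma}
\begin{proof}
Let $\Gamma_m$ be the union of those edges of $m$-cells whose two endpoints lie in $\Om$. Then $t\ge l^{-m}$ on $\Gamma_m$. We first prove the following claim. If two $m$-cells are joined by a chain of $k$ face-adjacent cells, then any of their vertices in $\Om$ are joined in $\Gamma_m$ by a path of length at most $Ckl^{-m}$.

Replace each cell of the chain whose center has $t<0$ by its mirror image. The two end cells do not change, since they have vertices in $\Om$. Consecutive cells remain face-adjacent or become equal. Indeed, a cell with center in $\{t=0\}$ is fixed by $R$, and face-adjacent cells with centers strictly on opposite sides are mirror images. Now all centers satisfy $t\ge0$. The common face of two distinct consecutive cells thus has its center in $\{t\ge0\}$ and is not contained in $\{t=0\}$, so it has a vertex in $\Om$. Finally, the vertices of a single cube at which $t>0$ are connected by edges on which $t>0$. This proves the claim.

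For $x\in\Om$, choose nested $m$-cells $Q_m(x)\ni x$, $m\in\Z$, and a vertex $q_m(x)\in\Om$ of each. The point $q_m(x)$ is also a vertex of an $(m+1)$-cell in $Q_m(x)$. By (C1) and the claim, it is joined to $q_{m+1}(x)$ in $\Gamma_{m+1}$ by a path of length at most $Cl^{-m}$.

Given $x\ne y$, choose $m$ with $l^{-m-1}\le|x-y|<l^{-m}$. The cells $Q_m(x)$ and $Q_m(y)$ have a common vertex. By (C2) and the claim, $q_m(x)$ and $q_m(y)$ are joined in $\Gamma_m$ by a path of length at most $Cl^{-m}$. Concatenate this path with those from $q_k(x)$ to $q_{k+1}(x)$ and from $q_k(y)$ to $q_{k+1}(y)$, for all $k\ge m$. On a piece of level $k$ we have $t\ge l^{-k-1}$, and the distance to $x$ or to $y$ is at most $Cl^{-k}$.
\end{proof}

The scale-invariant boundary Harnack principle holds on uniform domains in any complete doubling metric space with a strongly local regular Dirichlet form satisfying the elliptic Harnack inequality. This is \cite[Theorem~1.1]{Ch24}, which builds on \cite{Li15,BM19}. For $\Om$ it gives the following statement.

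\begin{theorem}[{\cite{Ch24}}]\label{th:bhp}
There are $A,C>1$ with the following property. Let $z\in H$ and $r>0$. Let $f\ge0$ and $u>0$ be harmonic on $\Om\cap B(z,Ar)$ and agree there with elements of $\cF_\Om$. Then
\[
\sup_{\Om\cap B(z,r)}f/u\le C\inf_{\Om\cap B(z,r)}f/u.
\]
\end{theorem}

If $f\in\cF$ vanishes q.e.\ on $H$, then $f\one_\Om\in\cF_\Om$. This holds because $\cC(X\setminus H)$ is the orthogonal sum of $\cC(\Om)$ and $\cC(R\Om)$. Hence Theorem~\ref{th:bhp} applies locally to odd harmonic functions that are non-negative on $\Om$.

We also have a \emph{reflection principle}. Let $B$ be a ball centered on $H$, and let $f\in\cF_\Om$ be bounded and weakly harmonic on $B\cap\Om$. Then $f-f\circ R$ is harmonic on $B$, since for $\ph\in\cC(B)$,
\[
\cE(f-f\circ R,\ph)=\cE\bigl(f,(\ph-\ph\circ R)\one_\Om\bigr)=0.
\]

The next lemma is a standard consequence of the boundary Harnack principle (compare \cite{KM23}), combined with the scale invariance of $X$.

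\begin{lemma}\label{lem:martin}
There are $\lm>1$ and an odd harmonic function $U$ on $X$ such that $U>0$ on $\Om$ and $U(lx)=\lm U(x)$. They have the following properties.
\begin{itemize}
\item[(i)] If $f$ is odd and harmonic on a ball $B$ centered on $H$, then $f/U$ extends continuously from $B\setminus H$ to $B$. Its value at $z\in B\cap H$ is positive if $f>0$ on $\Om$ near $z$.
\item[(ii)] If $f$ is odd and harmonic near $0$, and $e$ is the value of $f/U$ at $0$, then $\lm^nf(l^{-n}\cdot)\to eU$ locally uniformly on $X$.
\item[(iii)] $U\circ\sg=U$ for every $\sg\in W$ with $t\circ\sg=t$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f$ and $u$ be real odd harmonic functions near $z\in H$, with $u>0$ on $\Om$ near $z$. We first show that, for some $e\in\R$ and $\gamma>0$,
\begin{equation}\label{eq:ratio}
f(x)/u(x)=e+O(|x-z|^\gamma)\qquad\text{as }\Om\ni x\to z.
\end{equation}
Take a small ball $B$ about $z$ and a cutoff $\chi$ equal to one near $\overline B$. Let $b\in\cF_\Om$ be the bounded function that is weakly harmonic on $B\cap\Om$ and equals $\chi|f|\one_\Om$ elsewhere. By the maximum principle, $b\ge|f|$ on $B\cap\Om$. Theorem~\ref{th:bhp} applied to $b$ and $u$ shows that $f/u$ is bounded near $z$.

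Let $M(r)$ and $m(r)$ be the supremum and the infimum of $f/u$ on $\Om\cap B(z,r)$. Apply Theorem~\ref{th:bhp} to $M(Ar)u-f$ and to $f-m(Ar)u$, and add the two inequalities. This gives
\[
M(r)-m(r)\le\frac{C-1}{C+1}\bigl(M(Ar)-m(Ar)\bigr)
\]
for small $r$, and \eqref{eq:ratio} follows. If $f>0$ on $\Om$ near $z$, then $e>0$, again by Theorem~\ref{th:bhp}.

Next we construct such a function $u$ near $0$. By Lemma~\ref{lem:uniform}, there is a bounded connected open set $\Om_1\subset\Om$ that contains $\Om\cap B(0,1)$ and a closed ball disjoint from $B(0,1)$. The Harnack inequality implies that the part of the form on $\Om_1$ is irreducible. So the equilibrium potential of the closed ball in $\Om_1$ is positive on $\Om\cap B(0,1)$, and it is harmonic there. Let $u$ be its odd extension.

By \eqref{eq:ratio} with $f=u(l^{-1}\cdot)$, there is $\lm>0$ such that
\[
\lm u(l^{-1}x)/u(x)=1+O(|x|^\gamma).
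\]
These errors are summable along $l^{-n}x$. Therefore $\lm^nu(l^{-n}\cdot)$ converges locally uniformly to an odd harmonic function $U$, which is positive on $\Om$ and satisfies $U(lx)=\lm U(x)$. Since $U$ is continuous and $U(0)=0$, we have $\lm>1$.

By \eqref{eq:ratio}, the function $f/U$ has a limit at each point of $B\cap H$, which gives (i). Assertion (ii) follows from (i) and the homogeneity of $U$. For (iii), apply (ii) to $U\circ\sg$ to get $U\circ\sg=eU$ with $e>0$. As $\sg$ has finite order, $e=1$.
\end{proof}

The boundary value of $f/U$ plays the role of a normal derivative, in the following sense.

\begin{lemma}\label{lem:flux}
Let $B$ be a ball centered on $H$. Let $f$ be real, even, continuous and locally in $\cF$ on $B$. Suppose that $f$ vanishes on $B\cap H$ and is harmonic on $B\setminus H$. Then $f/|U|$ extends continuously to $B$. If $e$ denotes this extension on $B\cap H$, then $f$ is harmonic on an open set $O\subset B$ if and only if $e=0$ on $O\cap H$.
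\end{lemma}
\begin{proof}
The extension exists by the reflection principle and Lemma~\ref{lem:martin}~(i). If $e(z)>0$, then $f\ge0$ near $z$, $f(z)=0$, and $f$ does not vanish identically near $z$. By the Harnack inequality, $f$ is not harmonic near $z$. The case $e(z)<0$ is the same.

Conversely, suppose that $e=0$ on $O\cap H$. Let $0\le\ph\in\cC(O)$ and $\eps>0$. Each of the two functions $s=\eps|U|\pm f$ vanishes on $H$, is harmonic off $H$, and is non-negative near $H\cap\supp\ph$. We claim that $\cE(s,\ph)\le0$.

Subtracting a test function supported off $H$, we may assume that $s\ge0$ near $\supp\ph$. Let $\chi_\delta$ be a smooth non-decreasing function that is $0$ on $(-\infty,\delta]$ and $1$ on $[2\delta,\infty)$. Testing with $\chi_\delta(s)\ph$ gives
\[
\int\chi_\delta(s)\,\dd\nu_{s,\ph}=-\int\ph\,\chi_\delta'(s)\,\dd\nu_s\le0.
\]
Since $\nu_s(\{s=0\})=0$, the claim follows as $\delta\to0$. Thus $|\cE(f,\ph)|\le-\eps\,\cE(|U|,\ph)$ for every $\eps>0$, and so $\cE(f,\ph)=0$.
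\end{proof}

From now on, $U_1$ and $\lm$ are given by Lemma~\ref{lem:martin} for $t=x_1$. We let $U_i$ be the composition of $U_1$ with the transposition of $x_1$ and $x_i$. By Lemma~\ref{lem:martin}~(iii), the map $\mathbf U=(U_1,\dots,U_D)$ satisfies
\begin{equation}\label{eq:equiv}
\mathbf U(\sg x)=\sg\mathbf U(x)\quad(\sg\in W),\qquad\mathbf U(lx)=\lm\mathbf U(x).
\end{equation}
It vanishes only at $0$, and $\lm>1$, so $\mathbf U\colon X\to\R^D$ is a proper map. For $f$ harmonic near $0$, put $f^{(i)}=(f-f\circ R_i)/2$, and let $e_i(f)$ be the value of $f^{(i)}/U_i$ at $0$. Then
\begin{equation}\label{eq:odd}
\lm^nf^{(i)}(l^{-n}\cdot)\to e_i(f)U_i\qquad\text{locally uniformly on }X.
\end{equation}

The following lemma is the only place where the diagonal hyperplanes are needed.

\begin{lemma}\label{lem:diag}
Let $f$ be harmonic near $0$ and invariant under $R_1,\dots,R_D$. Let $\tau\in W$ be a transposition of two coordinates. Then $\lm^n(f-f\circ\tau)(l^{-n}\cdot)\to0$ locally uniformly on $X$.
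\end{lemma}
\begin{proof}
We may assume that $\tau$ exchanges $x_1$ and $x_2$. Let $V$ and $\lm'$ be given by Lemma~\ref{lem:martin} for $t=x_1-x_2$. The map $\tau R_1R_2$ preserves $t$, so it preserves $V$. Since $V\circ\tau=-V$, we get $V\circ R_1R_2=-V$, and hence $V=V^{(1)}+V^{(2)}$. By \eqref{eq:odd}, the sequence
\[
\lm^nV(l^{-n}\cdot)=(\lm/\lm')^nV
\]
converges. Therefore $\lm\le\lm'$.

By Lemma~\ref{lem:martin}~(ii), $(\lm')^n(f-f\circ\tau)(l^{-n}\cdot)\to eV$ for some constant $e$. On the hyperplane $\{x_1=-x_2\}$, the map $\tau$ agrees with $R_1R_2$, so $f-f\circ\tau$ vanishes there. This hyperplane contains the point $(1,-1,0,\dots,0)\in X$, at which $V>0$. Thus $e=0$, and the assertion follows from $\lm\le\lm'$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}
\subsection{Non-polar points}
We use the following theorem of De Philippis and Rindler \cite[Corollary~1.12]{DR16}. Let $\kappa$ be a finite compactly supported measure on $\R^2$, and let $N$ be a bounded Borel function with values in the $2\times2$ matrices. If the divergence of each row of $N\kappa$ is a finite measure, then $\one_{\{\det N\ne0\}}\kappa\ll\cL^2$.

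\begin{proof}[Proof of Theorem~\ref{th:polar}]
Let $G_1$ be the $1$-resolvent. The space $G_1(C_c(K))$ is dense in $\cF$. Take $f_i=G_1g_i$ in this space, $i=1,2$, as bounded Borel quasi-continuous functions. Put
\[
f=(f_1,f_2),\qquad Z=\Bigl(\frac{\dd\nu_{f_i,f_j}}{\dd\nu}\Bigr)_{i,j=1}^2,\qquad A=\{\det Z>0\}.
\]
By Theorem~\ref{th:index}, it suffices to show that $\nu(A\setminus P)=0$. Let $\kappa=f_*(\nu_{f_1}+\nu_{f_2})$.
\smallskip

\textbf{Step 1 (Absolute continuity of the image).} We show that $f_*(\nu|_A)\ll\cL^2$. This is a case of the energy image density property, and we reproduce the argument of \cite{EM25}.

Write $f_*\nu_{f_i,f_j}=N_{ij}\kappa$. For $\Phi\in C_c^\infty(\R^2)$, the chain rule gives
\[
\sum_j\int\partial_j\Phi\,N_{ij}\,\dd\kappa=2\cE\bigl(f_i,\Phi(f)-\Phi(0)\bigr)=2\int(g_i-f_i)\bigl(\Phi(f)-\Phi(0)\bigr)\,\dd\mu.
\]
Since $g_i-f_i\in L^1(K,\mu)$, the rows of $N\kappa$ have finite measures as their divergences. Hence $\one_{\{\det N\ne0\}}\kappa\ll\cL^2$.

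On $E=\{\det N=0\}$, choose a Borel unit vector field $\xi$ with $N\xi=0$. Then
\[
\int_{f^{-1}(E)}\xi(f)^\top Z\,\xi(f)\,\dd\nu=\int_E\xi^\top N\xi\,\dd\kappa=0,
\]
so $\nu(A\cap f^{-1}(E))=0$. As $\nu|_A\ll\nu_{f_1}+\nu_{f_2}$, the claim follows.
\smallskip

\textbf{Step 2 (Almost every fiber has zero capacity).} For $\cL^2$-a.e.\ $a\in\R^2$, we have $a\ne0$, $\mu(\{f=a\})=0$, and there is $b<\infty$ such that the disc of radius $r$ about $a$ has $\kappa$-measure at most $br^2$ for all $r>0$. Fix such a point $a$, and let $r(z)$ be the Euclidean distance from $z$ to $a$.

For small $\eps$, choose a smooth function $\Psi_\eps\colon\R^2\to[0,1]$ that equals $1$ for $r\le\eps^2$, vanishes for $r\ge\eps$, and satisfies $|\nabla\Psi_\eps|\le2/(r\log(1/\eps))$. Then $\Psi_\eps(f)\in\cF$. Summing over dyadic annuli, we get
\[
2\cE(\Psi_\eps(f),\Psi_\eps(f))\le\int|\nabla\Psi_\eps|^2\,\dd\kappa\le\frac{Cb}{\log(1/\eps)}\to0\qquad(\eps\to0).
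\]
Also $\Psi_\eps(f)\to0$ in $L^2(K,\mu)$, because $f_i\in L^2(K,\mu)$, $a\ne0$ and $\mu(\{f=a\})=0$. The function $\Psi_\eps(f)$ is quasi-continuous and equals $1$ on $f^{-1}(a)$. Hence $\Cp_1(f^{-1}(a))=0$ by \cite[Theorem~2.1.5]{FOT11}.

By Step~1, for $\nu$-a.e.\ $x\in A$ this applies to $a=f(x)$. Therefore $x\in P$.
\end{proof}

\subsection{Generalized Sierpinski carpets}
The proof of Theorem~\ref{th:carpet} consists of three propositions. The first is a version of the blow-up argument of \cite{Hi13}.

\begin{proposition}\label{prop:conformal}
If $\dm\ge2$, then there is a conformal harmonic function on some open set $O\subset K$ which is non-constant on a cell contained in $O$.
\end{proposition}
\begin{proof}
By (F3), the intersections of $K$ with the open cubes of the cells form a sequence of partitions satisfying (A2) of \cite{Hi25}. By \cite[Proposition~3.12]{Hi25}, the bounded functions in $\cF$ that are harmonic on every member of one of these partitions are dense in $\cF$. By Theorem~\ref{th:index} and (F3), there are therefore real harmonic functions $f_1,f_2$ on an open set with the following property. If $\eta=\nu_{f_1}+\nu_{f_2}$, then $Z=(\dd\nu_{f_i,f_j}/\dd\eta)_{i,j=1}^2$ is invertible on a set of positive $\eta$-measure.

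By the differentiation theorem for Radon measures on $\R^D$, we can choose an $\eta$-Lebesgue point $x$ of $Z$ such that $Z(x)$ is invertible and $\liminf_{r\to0}r^{-D}\eta(B(x,r))>0$. Let $(c_1,c_2)^\top=Z(x)^{-1/2}(1,\sqrt{-1})^\top$, and put
\[
g=c_1(f_1-f_1(x))+c_2(f_2-f_2(x)).
\]
Then, as $r\to0$,
\begin{equation}\label{eq:leb}
|\nu_{g,g}|(B(x,r))=o\bigl(\nu_g(B(x,r))\bigr),\qquad\nu_g(B(x,r))\ge cr^D.
\end{equation}

Put $r_m=l^{-m}$ and $s_m=\sup_{B(x,r_m)}|g|$. Choose $a_m\in r_m\Z^D$ with $|a_m-x|\le r_m/2$. After rescaling, the $m$-cells meeting $B(a_m,8r_m)$ form one of finitely many patterns. For each pattern that occurs, fix one ball of this kind as a model. Let $T_m$ be the local similarity, composed of a dilation and a translation, from the appropriate model ball onto $B(a_m,8r_m)$.

Since $l\ge3$, we have $B(a_m,8r_m)\subset B(x,r_{m-2})$. Applying \eqref{eq:cacc} to $g\circ T_m$ on the finitely many model balls gives
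\[
\nu_g(B(a_m,7r_m))\le C\rho^ms_{m-2}^2
\]
for large $m$. By \eqref{eq:leb}, $s_m$ decays at most exponentially. Hence there is $M$ such that $s_{m-2}\le Ms_m$ for infinitely many $m$. We keep only such $m$, and only those with one fixed model ball $B(a,8r)$.

The harmonic functions $g_m=s_m^{-1}g\circ T_m$ are bounded by $M$ on $B(a,8r)$. By Lemma~\ref{lem:compact}, a subsequence converges to a harmonic function $h$. We have
\[
B(a_m,6r_m)\subset B(x,13r_m/2)\subset B(a_m,7r_m).
\]
So \eqref{eq:leb} and \eqref{eq:cacc} give
\[
|\nu_{g_m,g_m}|(B(a,6r))\le o(1)\,\nu_{g_m}(B(a,7r))\to0.
\]
Thus $h$ is conformal on $O=B(a,6r)$.

Finally, $g_m$ vanishes at $T_m^{-1}(x)$, and $|g_m|\ge1/2$ at some point at distance less than $r$ from it. These two points lie in intersecting cells of side $r$, both contained in $O$. On one of these cells, $g_m$ takes two values that differ by at least $1/4$. There are only finitely many such cells, so $h$ is non-constant on one of them.
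\end{proof}

The second proposition finds a full vertex at which a normal derivative does not vanish. Some care is needed, because the boundary of a face may have positive capacity, and we must show that it carries no flux.

\begin{proposition}\label{prop:vertex}
Let $u$ be real and harmonic on an open set $O\subset K$, and non-constant on a cell contained in $O$. Then there are a full vertex $v\in O$ and an index $i$ such that $e_i(u(v+l^{-n}\cdot))\ne0$ for all large $n$.
\end{proposition}
\begin{proof}
Let $m$ be the level of the given cell $Q_0$. For each $m$-cell $Q$, define
\[
\Lambda_Q(\ph)=\tfrac12\nu_{u,\ph}(Q),\qquad\ph\in\cC(O).
\]
By \eqref{eq:cell}, this depends only on the restrictions of $u$ and $\ph$ to $Q$. By (F3) and harmonicity, $\sum_Q\Lambda_Q=0$. Let $Y\subset O$ be the union of the supports of the functionals $\Lambda_Q$. Taking $\ph=u$ near $Q_0$ shows that $\Lambda_{Q_0}\ne0$, so $Y\ne\emptyset$.

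Choose $z\in Y$ for which the set $I=\{i\mid z_i\in l^{-m}\Z\}$ has the fewest elements. Dilate by $l^m$ and translate by an integer vector so that $z\in[0,1)^D$. Then $z_i=0$ exactly for $i\in I$. Let $W_I$ be the group generated by the $R_i$ with $i\in I$. The cells containing $z$ are now $\sg(K)$, where $\sg$ ranges over a subset $\Sigma$ of $W_I$. We write $\Lambda_\sg$ for the corresponding functionals.

Let $B$ be a small ball about $z$ in $X$. It is covered by the cells $\sg(K)$, $\sg\in W_I$, and the dilated carpet corresponds to the part of $B$ covered by those with $\sg\in\Sigma$. By the choice of $z$,
\[
Y\cap B\subset E:=\{x\mid x_i=0\text{ for all }i\in I\}.
\]

For $\sg\in\Sigma$, extend $u|_{\sg(K)}$ to $B$ by even reflections:
\[
u_\sg(x)=u\bigl(\sg(|x_1|,\dots,|x_D|)\bigr).
\]
This function is continuous, locally in $\cF$, and $W_I$-invariant. Its harmonicity can thus be checked with $W_I$-invariant test functions $\ph$, and for these
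\[
\cE(u_\sg,\ph)=2^{\#I}\Lambda_\sg(\ph).
\]
The restriction to $\sg(K)$ of any test function supported near $z$ extends to an invariant test function. We conclude that:
\begin{itemize}
\item each $u_\sg$ is harmonic on $B\setminus E$;
\item some $u_\sg$ is not harmonic on $B$;
\item $\sum_{\sg\in\Sigma}u_\sg$ is harmonic on $B$.
\end{itemize}

By (C2), the cells $\sg(K)$, $\sg\in\Sigma$, are face-connected. If $u_\sg-u_{\sg'}$ were harmonic on $B$ for every face-adjacent pair, then every $u_\sg$ would be harmonic on $B$, by the third item. So there are $i\in I$ and $\sg,R_i\sg\in\Sigma$ such that $f=u_\sg-u_{R_i\sg}$ is not harmonic on $B$.

This function is even in $x_i$, vanishes on $H=X\cap\{x_i=0\}$, and is harmonic off $E\subset\{x_i=0\}$. Let $e$ be the boundary value of $f/|U_i|$. By Lemma~\ref{lem:flux}, $\{e\ne0\}$ is a non-empty relatively open subset of $B\cap H$, and it is contained in $E$. Being open in $H$, it contains the intersection of $H$ with some small cell that has a face in $\{x_i=0\}$. No coordinate $x_j$ with $j\ne i$ vanishes at all the vertices of this face. Hence $I=\{i\}$.

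It follows that $\Sigma=W_I$. So the dilated carpet coincides with $X$ on $B$, and $f=\pm(u-u\circ R_i)$ on $B\cap\{x_i>0\}$. By Lemma~\ref{lem:full}, applied to the small cell and its mirror image, $\{e\ne0\}$ contains a full vertex $v$. Near $v$, the function $u-u\circ R_i$ has a constant non-zero sign on $\{x_i>0\}$. The assertion now follows from Lemma~\ref{lem:martin}~(i), applied in the cone at $v$.
\end{proof}

The third proposition is the key step.

\begin{proposition}\label{prop:key}
Suppose that there is a conformal harmonic function $h$ near $0$ in $X$ with $e_1(h)\ne0$. Then $\nu_{U_i,U_j}=\delta_{ij}\nu_{U_1}$ on $X$ for all $i,j=1,\dots,D$.
\end{proposition}
\begin{proof}
We may assume that $h(0)=0$. Write $e_i=e_i(h)$. The proof has four steps.
\smallskip

\textbf{Step 1 (Blow-up at the vertex).} Let $s_n=\sup_{B(0,l^{-n})}|h|$, which is defined and finite for $n\ge n_0$. By \eqref{eq:odd} and $e_1\ne0$, the numbers $\theta_n=(\lm^ns_n)^{-1}$ are bounded for large $n$. Hence $(2\lm)^ns_n\to\infty$, and this sequence equals its running maximum for infinitely many $n$. For such $n$,
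\[
s_{n-j}\le(2\lm)^js_n,\qquad0\le j\le n-n_0.
\]
So the functions $h_n=s_n^{-1}h(l^{-n}\cdot)$ are bounded by $(2\lm)^j$ on $B(0,l^j)$.

By Lemma~\ref{lem:compact}, along a subsequence we have $\theta_n\to\theta\in[0,\infty)$ and $h_n\to g$ locally uniformly on $X$. The limit $g$ is conformal and harmonic, with $g(0)=0$ and $\sup_{B(0,1)}|g|=1$. All limits below are taken along this subsequence.
\smallskip

\textbf{Step 2 (The even part is invariant under $W$).} By \eqref{eq:odd},
\begin{equation}\label{eq:oddlimit}
\theta_n^{-1}h_n^{(i)}\to e_iU_i,\qquad\text{and so}\qquad g^{(i)}=\theta e_iU_i.
\end{equation}
Together with \eqref{eq:equiv}, this shows that
\[
w:=g-\theta\sum_{i=1}^De_iU_i
\]
is invariant under $R_1,\dots,R_D$. Thus $w$ is the average of $g$ over the group of sign changes. If $f$ is the corresponding average of $h$, then $w=\lim\theta_n\lm^nf(l^{-n}\cdot)$. By Lemma~\ref{lem:diag}, $w\circ\tau=w$ for every transposition $\tau$. Therefore $w$ is invariant under $W$.
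\smallskip

\textbf{Step 3 (The even part vanishes).} Both $h_n$ and $h_n\circ R_1$ are conformal. Hence
\[
\nu_{h_n+h_n\circ R_1,\ h_n-h_n\circ R_1}=\nu_{h_n,h_n}-\nu_{h_n\circ R_1,\,h_n\circ R_1}=0.
\]
Divide by $4\theta_n$ and pass to the limit, using \eqref{eq:oddlimit} and Lemma~\ref{lem:compact}. Because the odd part has been normalized separately, this is informative even when $\theta=0$. Since $e_1\ne0$, we obtain
\[
\nu_{w,U_1}+\theta\sum_{j\ge2}e_j\nu_{U_j,U_1}=0.
\]
The map $R_2\cdots R_D$ fixes $w$ and $U_1$, and changes the sign of $U_j$ for $j\ge2$. Taking images under this map gives the same identity with the opposite sign in front of the sum. Thus $\nu_{w,U_1}=0$. By Step~2 and \eqref{eq:equiv}, it follows that
\[
\nu_{w,U_i}=0\qquad\text{for \emph{every} }i=1,\dots,D.
\]

Let $0\le\Phi\in C_c^\infty(\R^D)$ and $\ph=\Phi(\mathbf U)$. Since $\mathbf U$ is proper, $\ph\in\cC(X)$. By the chain rule, $\nu_{w,\ph}=0$. Testing the harmonicity of $w$ with $\ph\bar w$ gives
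\[
0=2\cE(w,\ph\bar w)=\int\ph\,\dd\nu_w+\int\bar w\,\dd\nu_{w,\ph}=\int\ph\,\dd\nu_w.
\]
As $\Phi$ is arbitrary, $\nu_w=0$. So $w$ is constant on each cell, and hence on $X$. Since $w(0)=0$, we have $w=0$. Since $g\ne0$, we also have $\theta>0$.
\smallskip

\textbf{Step 4 (Symmetrization).} We now know that $\sum_ie_iU_i=g/\theta$ is conformal. By \eqref{eq:equiv}, the same is true when $(e_1,\dots,e_D)$ is replaced by its image under any element of $W$. In particular,
\[
\sum_{i,j}\eps_i\eps_je_ie_j\nu_{U_i,U_j}=0\qquad\text{for all }(\eps_1,\dots,\eps_D)\in\{\pm1\}^D.
\]
Averaging over the signs, first with weight $1$ and then with weight $\eps_i\eps_j$, we get
\begin{equation}\label{eq:relations}
\sum_ie_i^2\nu_{U_i}=0,\qquad e_ie_j\nu_{U_i,U_j}=0\quad(i\ne j).
\end{equation}
Both relations remain valid when the $e_i$ are permuted.

The measures $\nu_{U_i}$ are positive and non-zero, and $e_1\ne0$. So the first relation forces $e_j\ne0$ for some $j\ne1$. The second relation then gives $\nu_{U_1,U_j}=0$. By symmetry, $\nu_{U_i,U_j}=0$ for all $i\ne j$.

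The first relation also shows that the numbers $e_i^2$ are not all equal. Choose $i$ and $j$ with $e_i^2\ne e_j^2$. Exchanging $e_i$ and $e_j$ in that relation and subtracting, we find
\[
(e_i^2-e_j^2)(\nu_{U_i}-\nu_{U_j})=0.
\]
So $\nu_{U_i}=\nu_{U_j}$ for this pair, and by symmetry for every pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:carpet}]
By Theorem~\ref{th:index}, $\dm\ge1$. Suppose that $\dm\ge2$, and let $h$ be given by Proposition~\ref{prop:conformal}. Apply Proposition~\ref{prop:vertex} to the real or the imaginary part of $h$, whichever is non-constant on the cell. Transfer $h$ to $X$ at the resulting full vertex and permute the coordinates. We obtain a conformal harmonic function near $0$ whose coefficient $e_1$ is non-zero. By Proposition~\ref{prop:key},
\[
\nu_{U_i,U_j}=\delta_{ij}\nu_{U_1},\qquad i,j=1,\dots,D.
\]

Choose a ball in $X$ that has positive $\nu_{U_1}$-measure. Multiply the $U_i$ by a cutoff equal to one on this ball, and transfer them to $K$ by a local similarity. This produces $D$ elements of $\cF$ whose matrix of energy densities has rank $D$ on a set of positive $\nu$-measure. These functions can be included in a dense sequence, so $\dm\ge D$ by Theorem~\ref{th:index}. This contradicts (F4).
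\end{proof}

\begin{remark}
The assumption that $S$ is a proper subset is needed only for (F4). For the full cube, $U_i$ is a multiple of $x_i$, the conclusion of Proposition~\ref{prop:key} is true, and $\dm=D$.
\end{remark}

\section{Examples}\label{sec:ex}
\subsection{The balance conditions}
We check that Theorem~\ref{th:polar} contains \cite[Theorem~3.3]{Hi25}. The labels and the notation in this subsection are those of that paper. In particular, $\Cp(\,\cdot\,;O)$ is the relative capacity in $O$, and harmonic functions need not be continuous.

\begin{proposition}
Assume {\rm(A1)}, {\rm(A2)}, and either {\rm(A3)} or {\rm(A3')} of \cite[Assumption~3.2]{Hi25}. Then $\nu(P)=0$.
\end{proposition}
\begin{proof}
By \cite[Proposition~3.13]{Hi25}, a point $x\in O$ with $\Cp(\{x\};O)>0$ does not belong to $P$.

Under (A3'), each member of a partition is covered, up to a set of zero capacity, by countably many compact sets $F$. Each $F$ lies in an open set $O$ such that
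\[
\Cp(\{x\};O)\ge C^{-1}\Cp(F;O)>0\qquad\text{for q.e.\ }x\in F.
\]
Hence $\nu(P)=0$.

Under (A3), let $h\in\cF$ be bounded and harmonic on every member of the $n$th partition. Let $O$ be a member of the $k$th partition, $k\ge n$, with $\nu_h(O)>0$, and let $V\subset O$ be its core. Then $\Cp(V;O)>0$ by \cite[Lemma~4.1~(i)]{Hi25}. So $\nu_h(V\cap P)=0$ by (A3)~(c), and (A3)~(a) gives
\[
\nu_h(O\setminus P)\ge\nu_h(V)\ge C^{-1}\nu_h(O).
\]
The partitions generate the Borel sets up to null sets \cite[Lemma~3.11]{Hi25}. The martingale convergence theorem therefore yields $\nu_h(P)=0$. Such functions $h$ are dense in $\cF$ \cite[Proposition~3.12]{Hi25}, so $\nu(P)=0$.
\end{proof}

The oscillation estimates (A3)~(b) and (A3')~(d) were not used. The lower bounds on the capacities of points entered only through their positivity.

\subsection{Resistance forms}
Suppose that $\cE\not\equiv0$, that $\cF\subset C(K)$, and that each evaluation map $f\mapsto f(x)$ is continuous on $\cF$. Then $P=\emptyset$, so $\dm=1$ by Theorem~\ref{th:polar}. This applies to every non-zero strongly local regular Dirichlet form arising from a resistance form. No volume doubling or other uniformity is needed, and the constants in the evaluation bounds may depend on $x$ in any way.

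\subsection{Carpets on which every point is polar}
If $\ds\ge2$ on a generalized Sierpinski carpet, then the heat kernel estimates of \cite{BB99} imply that $P=K$. Thus neither Theorem~\ref{th:polar} nor the criterion of \cite{Hi25} applies. This is the case for the Menger sponge, and for the standard carpet in dimension $D\ge3$, which is built by removing the central cube out of $3^D$. The spectral dimension of the latter tends to infinity with $D$ \cite{BB99}. By Theorem~\ref{th:carpet}, on each of these spaces every martingale additive functional of finite energy is a stochastic integral with respect to a single one.

\begin{remark}
These examples show that the condition $\nu(P)=0$ in Theorem~\ref{th:polar} is not necessary for $\dm=1$. Brownian motion on $\R^2$ shows that it cannot be omitted. Our treatment of polar points uses both self-similarity and the full symmetry group of the cube, and we do not obtain a criterion for general spaces on which $\nu(P)>0$.
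\end{remark}

\end{document}
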